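# Global nonlinear *Landau damping* in the synchronization of conformist and contrarian oscillators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Phase oscillators whose coupling is proportional to their natural frequency split into *conformists* and *contrarians*, and linear theory predicts that their order parameter is Landau damped. We prove that the damping occurs in the full nonlinear dynamics, even from initial states far from incoherence. The tool is a sum rule that writes the nonlinear response of the ensemble as a positive superposition of linear responses. It gives explicit criteria for general frequency distributions. For a Lorentzian distribution and coupling $\kappa\le1$, perturbations of any size are damped up to the exact synchronization threshold. For $\kappa>1$ we obtain damping of small perturbations in the whole stable range, and of large ones when contrarians strongly prevail. In the classical Kuramoto model with frequency density $g$, every initial state relaxes to incoherence when $K<2/(\pi\max g)$. This is Kuramoto's threshold for every symmetric unimodal $g$.

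---

In 1946 Landau found that the electric field of a collisionless plasma can die out although nothing in the equations dissipates [1]. His argument was linear. A nonlinear proof of this Landau damping (LD) came 65 years later, for small and very smooth perturbations [2].

Strogatz, Mirollo and Matthews recognized the same mechanism in the Kuramoto model [3,4]. There, nonlinear LD is established near the incoherent state or for weak coupling [5–8]. Convergence from arbitrary initial states, a problem raised in Ref. [9], is less well understood. The best result known to us is Dietert's [7]. It makes the order parameter square integrable in time, for data of finite energy, when $K<2/\int_0^\infty|\hat g|$, where $\hat g$ is the Fourier transform of the frequency distribution (FD) $g$. For an even unimodal FD this reaches Kuramoto's threshold $2/[\pi g(0)]$ only if $\hat g\ge0$, and for the uniform FD it gives nothing.

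Qiu *et al.* [10] found LD among conformists and contrarians with a Lorentzian FD, at a rate set by a *ghost* eigenvalue. Xu *et al.* [11] extended the calculation to other weights and FDs. Both derivations use the linearized equation. Yet the simulations in both works start from full coherence, where linearization is not justified.

In this Letter we prove nonlinear LD for such large perturbations. We consider

$$\dot\theta_j=\omega_j+\frac{b(\omega_j)}{N}\sum_{n=1}^N\sin(\theta_n-\theta_j),\qquad b(\omega)=K+\kappa\omega, \tag{1}$$

with $K,\kappa\ge0$ not both zero. For $K=0$ this is the model of Ref. [10], with conformists at $\omega>0$ and contrarians at $\omega<0$. For $\kappa=0$ it is Kuramoto's model. We assume only that the density $g$ and the product $bg$ are square integrable.

In the limit $N\to\infty$, an initial state is a probability measure $\rho(d\theta,d\omega)$, possibly singular, with frequency marginal $g$. The incoherent state is $\rho_0=g\,d\theta\,d\omega/2\pi$. In terms of the order parameter $z=re^{i\phi}$, the variable $\alpha=e^{i\theta}$ obeys

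$$\dot\alpha=i\omega\alpha+\tfrac12b(\omega)\,(z-\bar z\alpha^2). \tag{2}$$

Let $\alpha(t,\omega;u)$ denote the solution of Eq. (2) with initial value $u$. A *solution* of the model is a continuous $z$ such that

$$z(t)=\int\alpha(t,\omega;e^{i\theta})\,d\rho . \tag{3}$$

Solutions always exist, and our statements apply to each of them. We call a solution *damped* if $\int_0^\infty r^2dt<\infty$. For a damped solution, $r\to0$, the shifts $\theta(t)-\omega t$ converge in probability, and the state converges weakly to $\rho_0$. These facts and all omitted proofs are in the Supplementary Information (SI).

We call $\rho$ *regular* if, for some finite positive measure $m$ on the circle,

$$\rho=\rho_0+F(\theta,\omega)\,m(d\theta)\,d\omega,\qquad \epsilon:=\int\|F(\theta,\cdot)\|_2\,m(d\theta)<\infty. \tag{4}$$

No smoothness is involved. Every square integrable density is regular. So is every state whose phases are independent of the frequencies, including the fully coherent one.

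Linear theory is governed by the susceptibility

$$\chi(\lambda)=\int\frac{b(\omega)g(\omega)}{\lambda-i\omega}\,d\omega,\qquad \mathrm{Re}\,\lambda>0,$$

whose roots $\chi(\lambda)=2$ are the growing modes. To go beyond it, we multiply Eq. (3) by $\bar z$ and integrate in time:

$$E:=\int_0^Tr^2dt=\int W(\omega;e^{i\theta})\,d\rho,\qquad W(\omega;u):=\int_0^T\bar z(t)\,\alpha(t,\omega;u)\,dt. \tag{5}$$

The following sum rule controls $W$.

**Lemma.** *Let $z$ be any continuous function on $[0,T]$ with $\kappa|z|\le k\le1$, and put $\sigma=1+\sqrt{1-k^2}$. For $|u|\le1$ and $\mathrm{Im}\,\omega\ge0$, $\alpha$ is analytic in $(\omega,u)$ and $|\alpha|\le1$. There is a function $P\ge0$ such that*

$$W(\omega;0)=b(\omega)\int\frac{P(s)\,ds}{i(s-\omega)}\quad(\mathrm{Im}\,\omega>0),\qquad M:=\int P\le\frac E\sigma. \tag{6}$$

*On the real axis, for all $|u|\le1$,*

$$|\mathrm{Re}\,W(\omega;u)|\le\pi|b|P+2\sqrt{\pi P},\qquad \|W(\cdot\,;u)-W(\cdot\,;0)\|_2^2\le8\pi M. \tag{7}$$

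For weak fields, $P$ is proportional to the power spectrum of $z$. The proof uses the Möbius structure of Eq. (2) [12] and the continuation to complex frequencies of Ott and Antonsen [13]. For $\kappa=0$, the bound on $M$ comes from the nonlinear Plancherel identity of scattering theory [14]. For $\kappa>0$ it is related to the Krein–de Branges formula for canonical systems [15]. The new step is to combine such a sum rule with the self-consistency relation (5).

Define, for real $\beta$,

$$\Lambda_*=\pi\|bg\|_\infty,\qquad \Lambda_\beta=\sup_{\mathrm{Re}\,\lambda>0}\mathrm{Re}\,[(1+i\beta)\chi(\lambda)]\ge0 .$$

The free parameter $\beta$ plays the role of Popov's multiplier in control theory [16].

**Theorem 1.** *Suppose $\kappa r\le k\le1$ on $[0,T]$, and put $\sigma=1+\sqrt{1-k^2}$. When $\kappa\le1$, this holds for all $T$ with $k=\kappa$, so that (a) and (b) give damping with no restriction on the size of the perturbation.*

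*(a) If $\Lambda_*<\sigma$, then for every initial state*

$$\int_0^Tr^2dt\le\frac{4\pi\sigma\|g\|_2^2}{(\sigma-\Lambda_*)^2}.$$

*(b) If $\Lambda_\beta<\sigma$, then for every regular initial state*

$$\int_0^Tr^2dt\le\frac{8\pi\sigma(1+\beta^2)\,\epsilon^2}{(\sigma-\Lambda_\beta)^2}.$$

*(c) For any $\kappa$, and with no assumption on $r$, let $\Lambda_\beta<2$. Then every regular state with small enough $\epsilon$ is damped, and $\kappa r\le1$ at all times.*

To prove (a), insert the first bound of Eq. (7) into Eq. (5). The Cauchy–Schwarz inequality gives

$$E\le\Lambda_*M+2\|g\|_2\sqrt{\pi M},$$

and $M\le E/\sigma$ yields the claim.

For (b), note that the average of $W(\omega;e^{i\theta})$ over $\theta$ is $W(\omega;0)$, by analyticity in $u$. Also $\int F\,m(d\theta)=0$, because $\rho$ and $\rho_0$ have the same marginal. Equations (5) and (7) therefore give

$$\Big|E-\int g(\omega)W(\omega;0)\,d\omega\Big|\le\epsilon\sqrt{8\pi M}. \tag{8}$$

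Since $W$ is bounded and $|b(\omega)|\le|b(\omega+i\delta)|$, dominated convergence and Eq. (6) give

$$\int gW(\omega;0)\,d\omega=\lim_{\delta\downarrow0}\int\frac{g(\omega)b(\omega)}{b(\omega+i\delta)}W(\omega+i\delta;0)\,d\omega=\lim_{\delta\downarrow0}\int\chi(\delta+is)P(s)\,ds.$$

The exchange of integrals is allowed because $bg\in L^2$. Multiplying by $1+i\beta$ and taking real parts, we get $E\le\Lambda_\beta M+\epsilon\sqrt{8\pi(1+\beta^2)M}$, and (b) follows.

The constant $\sigma$ cannot be improved in general. For every small $k$, the SI constructs an undamped traveling wave with $\kappa r=k$ and $\Lambda_*=\sigma$.

Setting $\kappa=0$ in (a) settles the subcritical regime of the classical model.

**Corollary.** *In the Kuramoto model with a bounded FD, every solution is damped if $K<2/(\pi\|g\|_\infty)$.*

This contains Dietert's range, because $\pi\|g\|_\infty\le\int_0^\infty|\hat g|$, and it needs no assumption on the initial phases. It is sharp for every even unimodal $g$ continuous at $0$, since partially locked states exist for all $K>2/[\pi g(0)]$ [3,9].

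We now turn to the setting of Ref. [10], namely $K=0$ and $g=(\gamma/\pi)/[(\omega-\Delta)^2+\gamma^2]$. With $w=\Delta+i\gamma$ one has $\chi=\kappa w/(\lambda-iw)$. Its continuation equals $2$ at

$$\mu=\Big(\frac{\kappa\Delta}2-\gamma\Big)+i\Big(\Delta+\frac{\kappa\gamma}2\Big),$$

which is the ghost eigenvalue of Ref. [10], up to complex conjugation.

**Theorem 2.** *For this model, let $\kappa\Delta<2\gamma$.*

*(a) If $\kappa\le1$, every regular state is damped. If $\kappa>1$, the same holds for small $\epsilon$. In either situation, if the initial phases are independent of the frequencies, then*

$$z(t)=C\,e^{\mu t}\,[1+o(1)], \tag{9}$$

*with $C\ne0$ unless $z(0)=0$.*

*(b) If $\kappa>1$ and $\Delta\le-6\kappa^{3/2}\gamma$, every state with $\rho\le\mathrm{const}\cdot\rho_0$ is damped.*

*(c) For any $\kappa$ and any initial density, either $r\to0$ or $\limsup_{t\to\infty}\kappa r\ge1$.*

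The three regimes of Ref. [10] now read as follows.

(Case 1) $\Delta>0$. Nonlinear LD holds for all $\kappa<\kappa^c=2\gamma/\Delta$. When $\Delta\ge2\gamma$, it holds in this whole range for regular perturbations of any size. The threshold is sharp, because undamped traveling waves exist for every $\kappa>\kappa^c$.

(Case 2) $\Delta=0$. Nonlinear LD holds for every $\kappa$, and for regular perturbations of any size when $\kappa\le1$. The decay rate in Eq. (9) is exactly $\gamma$.

(Case 3) $\Delta<0$. The same holds with rate $\gamma+\kappa|\Delta|/2$, and Theorem 2(b) extends the damping of large perturbations up to $\kappa=(|\Delta|/6\gamma)^{2/3}$. Some hypothesis on the initial state is necessary here. For $\kappa>2\gamma/|\Delta|$, the value called $\kappa_3^c$ in Ref. [10], there is a singular undamped wave whose locked contrarians sit at their repelling phase.

These results cover the simulations of the weight $b=\kappa\omega$ published in Fig. 1 of Ref. [11], which start from full coherence. The Lorentzian runs ($\kappa=\gamma=1$, $\Delta=0,\pm1$) fall under Theorem 2(a). The run with the uniform FD on $(-1,1)$ and $\kappa=0.8$ falls under Theorem 1(a), since $0.4\pi<1.6$.

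Ghost eigenvalues also bound the nonlinear decay for other FDs. Call the state (4) *analytic* if $g$ and $F(\theta,\cdot)$ extend analytically to a strip $0\le\mathrm{Im}\,\omega\le a$, with $(1+|\omega|^2)|g|$ bounded and $(1+|\omega|^2)|F|\le1$ there. Then $\chi$ continues to $\mathrm{Re}\,\lambda>-a$.

**Theorem 3.** *Let the initial state be analytic, and let $\chi(\lambda)\ne2$ for $\mathrm{Re}\,\lambda\ge-c$, where $0<c<a$. Then $r=O(e^{-ct})$ for every damped solution with $\kappa r\le1$ at all times. For any $\kappa$, all solutions have these properties if the total mass $\|m\|$ is small enough.*

In summary, a sum rule for the driven oscillators turns bounds on the linear susceptibility into nonlinear, and often global, LD. It shows that the ghost eigenvalue of conformists and contrarians is the exact decay rate even from full coherence when $\kappa\le1$. It also shows that Kuramoto's threshold is the threshold of global stability for all symmetric unimodal FDs. One question remains open. For $\kappa>1$, outside the range of Theorem 2(b), we have not excluded large solutions on which $\kappa r$ keeps returning to the level $1$, where the mean field can halt an oscillator.

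## Supplementary Information

We use three standard facts [17]. A bounded harmonic function in the upper half-plane is the Poisson integral of its boundary values. The Hilbert transform $\mathcal H$ is an isometry of $L^2$. It satisfies $|\{|\mathcal Hf|>\delta\}|\le C\|f\|_1/\delta$.

### S1. Existence of solutions

If $|z|\le1$, the right side of Eq. (3) is bounded by $1$ and has the modulus of continuity

$$\varpi(\tau)=\int g\,\min\{2,(|\omega|+|b|)\tau\}\,d\omega,$$

which tends to $0$ with $\tau$. Functions with these two properties form a convex set that is compact for locally uniform convergence. By dominated convergence, Eq. (3) maps this set continuously into itself. The Schauder–Tychonoff theorem gives a solution.

### S2. Proof of the Lemma

*Linear system.* Write $\alpha=p/q$, where

$$\dot p=\tfrac i2\omega p+\tfrac12bzq,\qquad \dot q=\tfrac12b\bar zp-\tfrac i2\omega q,\qquad (p,q)(0)=(u,1).$$

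Put $\omega=x+iy$ with $y\ge0$, and $Q_\pm=|q|^2\pm|p|^2$. Direct differentiation gives

$$\dot Q_-=y\,[Q_+-2\kappa\,\mathrm{Im}(\bar zp\bar q)]\ge y(1-\kappa r)\,Q_+, \tag{S1}$$

$$\dot Q_+=yQ_-+2b(x)\,\mathrm{Re}(\bar zp\bar q)\le\sqrt{y^2+b(x)^2r^2}\;Q_+. \tag{S2}$$

The last step uses $Q_-^2+4|pq|^2=Q_+^2$. By (S1), $|p|\le|q|$. Since $(p,q)$ never vanishes, $q\neq0$. Thus $\alpha$ is analytic and $|\alpha|\le1$.

Now $\dot q/q=\frac12b\bar z\alpha-\frac i2\omega$, and $q$ is affine in $u$. Hence

$$e^{bW(\omega;u)/2}=e^{i\omega T/2}q(T)=A(\omega)\,[1+\zeta(\omega)u]. \tag{S3}$$

Here $|\zeta|<1$, because the left side has no zero with $|u|\le1$. By continuity in $u$,

$$D:=W(\omega;u)-W(\omega;0)=\frac2b\log(1+\zeta u),$$

with the principal logarithm.

For real $\omega$, $Q_-$ is conserved and the system is invariant under $(p,q)\mapsto(\bar q,\bar p)$. Its fundamental matrix is therefore in $SU(1,1)$, which gives

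$$|A|^2(1-|\zeta|^2)=1. \tag{S4}$$

For real $\omega$, Eqs. (S3) and (S4) require no bound on $\kappa r$.

*Positivity.* Duhamel's formula for Eq. (2) reads

$$\alpha(t)=ue^{i\omega t}+\frac b2\int_0^te^{i\omega(t-s)}(z-\bar z\alpha^2)(s)\,ds, \tag{S5}$$

and it implies

$$|\alpha(t)|\le|u|e^{-yt}+|b|\int_0^te^{-y(t-s)}r(s)\,ds. \tag{S6}$$

Taking $u=0$ in (S5), we find $W(\omega;0)=b\,h(\omega)$ with

$$h(\omega)=\frac12\iint_{0<s<t<T}\bar z(t)\,e^{i\omega(t-s)}(z-\bar z\alpha^2)(s)\,ds\,dt.$$

The function $h$ is bounded and analytic in the closed upper half-plane. On the real axis define $P=\mathrm{Re}\,h/\pi$. By (S3) and (S4),

$$\pi b^2P=2\log|A|=-\log(1-|\zeta|^2)\ge0. \tag{S7}$$

*Total mass.* Poisson's formula and monotone convergence give $M=\lim_{y\to\infty}y\,\mathrm{Re}\,h(iy)$. Let $S=\max_t|\alpha(t,iy;0)|\le1$. Young's inequality gives

$$y\,|h(iy)|\le\tfrac12(1+S^2)\,E.$$

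This proves $M\le E$, which is the claim for $k=1$.

Let $k<1$ and put $k_y=|b(iy)|\max r/y$, so that $\limsup_{y\to\infty}k_y\le k$. By (S5), $S\le\frac12k_y(1+S^2)$. When $k_y<1$, the larger root of the corresponding quadratic exceeds $1$, so $S$ is at most the smaller root. Therefore

$$\tfrac12(1+S^2)\le\Big(1+\sqrt{1-k_y^2}\Big)^{-1},$$

and $M\le E/\sigma$.

The analytic functions $h$ and $\int P(s)\,ds/[i(s-\omega)]$ have the same real part, and both vanish as $\omega\to i\infty$. They are therefore equal, which proves Eq. (6).

*Dependence on $u$.* By (S4), $|A(1+\zeta u)|$ lies between $|A|(1+|\zeta|)$ and its reciprocal. By (S7), $|\zeta|\le|b|\sqrt{\pi P}$. Hence

$$\tfrac12|b|\,|\mathrm{Re}\,W(\omega;u)|\le\log|A|+|\zeta|\le\tfrac12\pi b^2P+|b|\sqrt{\pi P},$$

which is the first bound in Eq. (7).

Next, $|\arg(1+\zeta u)|\le\arcsin|\zeta|$, and $t^2\le-2\log\cos t$ on $[0,\pi/2)$. With (S7), this gives on the real axis

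$$|\mathrm{Im}\,D|\le2\sqrt{\pi P}. \tag{S8}$$

Let $|u|<1$. The function $D$ is bounded and analytic, and $D(iy)\to0$ as $y\to\infty$. For $\kappa>0$ this limit follows from $|bD|\le-2\log(1-|u|)$, and for $\kappa=0$ from (S6). So $\mathrm{Re}\,D=\pm\mathcal H\,\mathrm{Im}\,D$, and

$$\|D\|_2^2=2\|\mathrm{Im}\,D\|_2^2\le8\pi M.$$

Fatou's lemma extends this to $|u|=1$. ∎

### S3. Consequences of damping

A uniformly continuous, square integrable function tends to zero, so $r\to0$. For large $t_0$ the Lemma therefore applies on any interval $[t_0,t_1]$, with $M\le\int_{t_0}^\infty r^2dt$. Since $\dot\theta-\omega=-b\,\mathrm{Im}(\bar z\alpha)$, Eq. (S8) gives, for every initial phase,

$$|\theta(t_1)-\theta(t_0)-\omega(t_1-t_0)|\le\pi b^2|\mathcal HP|+2|b|\sqrt{\pi P}.$$

As $t_0\to\infty$, the right side tends to zero in measure on bounded sets of frequencies, uniformly in $t_1$. Thus $\theta(t)-\omega t$ converges in $\rho$-probability to some $\theta_\infty$. For bounded $f$ and integer $l\ne0$,

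$$\int f(\omega)e^{il\theta(t)}d\rho=\int f(\omega)e^{il\theta_\infty}e^{il\omega t}d\rho+o(1).$$

This tends to zero by the Riemann–Lebesgue lemma, which proves weak convergence to $\rho_0$. ∎

### S4. Proof of Theorem 1(c)

We may assume $\kappa>0$. Choose $k\in(0,1]$ with $\Lambda_\beta<1+\sqrt{1-k^2}$, and $\tau>0$ with $\kappa\varpi(\tau)<k/2$. For every $R$,

$$r(0)\le\epsilon\sqrt{2R}+2\int_{|\omega|>R}g,$$

so $\kappa r(0)<k/2$ for small $\epsilon$.

Suppose $\kappa r$ first reaches $k$ at time $T$. Then $T>\tau$ and $\kappa r\ge k/2$ on $[T-\tau,T]$, so $E\ge\tau k^2/4\kappa^2$. For small $\epsilon$ this contradicts part (b). Hence $\kappa r<k$ at all times, and part (b) holds for all $T$. ∎

### S5. Proof of Theorem 2

*Part (a).* The range of $\chi$ is the disc with centre $\kappa w/2\gamma$ and radius $\kappa|w|/2\gamma$. Hence

$$\Lambda_\beta=\frac\kappa{2\gamma}\,(\mathrm{Re}\,v+|v|),\qquad v=(1+i\beta)w.$$

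For $\Delta\neq0$, the choice $\beta=\gamma/|\Delta|$ gives $\Lambda_\beta=\kappa\max(\Delta,0)/\gamma$. For $\Delta=0$, $\Lambda_\beta\to0$ as $\beta\to\infty$. Theorem 1(c) thus covers small $\epsilon$, and Theorem 1(b) covers $\Delta\le0$ with $\kappa\le1$.

It remains to treat $\Delta>0$ with $\kappa\le1$. Since $g$ is the Poisson kernel at $w$, we have $\int gW(\omega;0)\,d\omega=W(w;0)$. By (S3) and (S2),

$$\kappa\,\mathrm{Re}[wW(w;0)]=\log|q(T)|^2-\gamma T\le\int_0^T\Big(\sqrt{\gamma^2+\kappa^2\Delta^2r^2}-\gamma\Big)dt\le\frac{\kappa^2\Delta^2}{2\gamma}E.$$

Equation (8) and $M\le E$ now give

$$\Delta\Big(1-\frac{\kappa\Delta}{2\gamma}\Big)E\le|w|\,\epsilon\sqrt{8\pi E},$$

which bounds $E$ uniformly in $T$.

Now let $\rho=\nu(d\theta)\,g\,d\omega$. In both situations $\kappa r\le1$ at all times, so Poisson's formula gives $z=\int\alpha(t,w;e^{i\theta})\,d\nu$. By Eq. (2),

$$\dot z=\mu z-\tfrac12\kappa w\,\bar z\,z_2,\qquad z_2=\int\alpha(t,w;e^{i\theta})^2\,d\nu.$$

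Since $r\in L^2(0,\infty)$, (S6) shows that $z_2\in L^1(0,\infty)$. The function $Z=e^{-\mu t}z$ obeys $|\dot Z|\le\frac12\kappa|w|\,|z_2|\,|Z|$. By Gronwall's inequality, $Z$ has a limit, which vanishes only if $Z(0)=0$. This is Eq. (9).

*Part (b).* Rescale time so that $\Delta=-1$ and $\gamma\le\kappa^{-3/2}/6$. We take the real part of Eq. (5) and split the frequencies at $-\delta$, with $\delta>0$ small.

For $\omega\le-\delta$, Eq. (S3) and $|A|\ge1$ give

$$\mathrm{Re}\,W(\omega;e^{i\theta})\le\frac2{\kappa\delta}\max\{-\log|1+\zeta e^{i\theta}|,\,0\}.$$

The logarithm has zero mean in $\theta$ and is at most $\log2$, so its negative part has mean at most $\log2$. As $\rho\le\mathrm{const}\cdot\rho_0$, the contribution of these oscillators to $E$ is bounded above uniformly in $T$.

On $U=\{\omega>-\delta\}$ we use that $g\le\gamma/[\pi(1+\omega)^2]$ for $\omega\ge0$. Up to errors that vanish with $\delta$,

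$$\|g\|_{L^1(U)}\le\frac\gamma\pi,\qquad\|g\|_{L^2(U)}\le\frac\gamma{\pi\sqrt3},\qquad\|\omega g\|_{L^\infty(U)}\le\frac\gamma{4\pi}.$$

Divide $[0,T]$ into finitely many intervals $I$, and write $E_I=\int_Ir^2dt$. A *quiet* interval begins as soon as $\kappa r\le1/2$ and ends when $\kappa r$ next reaches $1$. On each remaining interval $\kappa r\ge1/2$, so $U$ contributes at most $2\kappa\|g\|_{L^1(U)}E_I\le0.8E_I$.

On a quiet interval the Lemma applies, whatever the phases at its start. There $U$ contributes at most

$$\pi\kappa\|\omega g\|_{L^\infty(U)}E_I+2\|g\|_{L^2(U)}\sqrt{\pi E_I}. \tag{S9}$$

Also $|\dot\theta|\le2|\omega|$ on such an interval, so in a time $\tau$ the field changes by at most

$$\int g\min\{2,2|\omega|\tau\}\,d\omega\le2\tau+2\sqrt\tau\int g\,|\omega+1|^{1/2}d\omega=2\tau+2\sqrt{2\gamma\tau}.$$

For $\tau=1/(12\kappa)$ this is at most $1/(2\kappa)$. Each completed quiet interval therefore ends with a stretch of length $\tau$ on which $\kappa r\ge1/2$, and so has $E_I\ge1/(48\kappa^3)$. Since

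$$\frac{\kappa\gamma}4+\frac{8\gamma\kappa^{3/2}}{\sqrt\pi}<0.8,$$

the expression (S9) is at most $0.8E_I$ for small $\delta$. A final unfinished interval adds at most a constant. Summing, $E\le0.8E+\mathrm{const}$.

*Part (c).* We adapt the attraction argument of Ott and Antonsen [13] to rough data. If $\limsup\kappa r<1$, restart the solution at a time after which $\kappa r\le k<1$. The state at that time still has a density.

For $y>0$, (S1) forces $|q|\to\infty$. The Wronskian of the linear system is constant, so

$$\alpha(t,\omega;u)-\alpha(t,\omega;0)=\frac u{q(t,\omega;u)\,q(t,\omega;0)}\to0.$$

These differences are bounded and analytic, and Poisson kernels span a dense subspace of $L^1$. They therefore tend to zero against every $L^1$ function of real $\omega$. Equation (3) then gives $z=\xi+o(1)$, where $\xi=\alpha(t,w;0)$. By Eq. (2),

$$\frac d{dt}|\xi|^2=|\xi|^2\,[\kappa\Delta(1-|\xi|^2)-2\gamma]+o(1).$$

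The bracket is bounded above by a negative constant, so $\xi\to0$ and $r\to0$. ∎

### S6. Proof of Theorem 3

We follow the Volterra approach of Refs. [4,6,7]. As long as $\kappa r\le1$, the frequency integral in Eq. (3) can be moved to the line $\Gamma=\{\mathrm{Im}\,\omega=a\}$. Thus $z=\langle\alpha\rangle$, where

$$\langle f\rangle=\int_\Gamma g\,f(\omega;0)\,d\omega+\int m(d\theta)\int_\Gamma F\,f(\omega;e^{i\theta})\,d\omega.$$

Inserting (S5) and using $\int F\,m(d\theta)=0$ gives, for almost every $t$,

$$z(t)=\langle ue^{i\omega t}\rangle+\frac12\int_0^tG(t-s)z(s)\,ds-\frac12\int_0^tH(s,t-s)\bar z(s)\,ds.$$

Here $G(\tau)=\int_\Gamma bg\,e^{i\omega\tau}d\omega$ and $H(s,\tau)=\langle b\,e^{i\omega\tau}\alpha(s)^2\rangle$ are Fourier transforms in the $L^2$ sense. The first term is $O(\|m\|e^{-at})$.

By the Plancherel and Cauchy–Schwarz inequalities, $e^{c\tau}G$ is integrable on $(0,\infty)$ and $\int_0^\infty e^{c\tau}|H(s,\tau)|\,d\tau\le Cn(s)$, where

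$$n(s)=\|bg\,\alpha(s,\cdot\,;0)^2\|_{L^2(\Gamma)}+\int\|bF\alpha(s,\cdot\,;e^{i\theta})^2\|_{L^2(\Gamma)}\,m(d\theta).$$

The Laplace transform of $G$ is $\chi$. The Paley–Wiener theorem [18] states that an integrable kernel has an integrable resolvent if its Laplace transform avoids the value $1$ in the closed right half-plane. Applying it to $\frac12e^{c\tau}G$, we obtain

$$J(T):=\int_0^Te^{ct}r\,dt\le C_1\|m\|+C_1\int_0^Tn(s)\,e^{cs}r(s)\,ds. \tag{S10}$$

If $r\to0$, then (S6) and dominated convergence give $n\to0$, so $J(\infty)<\infty$. Using (S6) again,

$$|\alpha|\le e^{-at}+\min\{1,|b|\,J(\infty)\,e^{-ct}\}\quad\text{on }\Gamma.$$

Hence $r=O((1+t)e^{-ct})$. Because $\chi$ vanishes at infinity, the hypothesis also holds for a slightly larger $c$, which removes the factor $1+t$.

For the last claim, consider the maximal time interval on which $J\le\delta$ and $\kappa r\le1$. There $|\alpha(s,\omega;0)|\le\min\{1,|b|\delta\}$ on $\Gamma$, so $n$ and $r$ are uniformly small when $\delta$ and $\|m\|$ are small. Choose $\delta$, and then $\|m\|$, so that

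$$C_1n\le\tfrac12,\qquad\kappa r\le\tfrac12,\qquad2C_1\|m\|<\delta.$$

Then (S10) gives $J\le2C_1\|m\|<\delta$. Both defining bounds are strictly improved, so the interval is $[0,\infty)$ and the solution is damped. ∎

### S7. Undamped traveling waves

We use Kuramoto's self-consistency construction [3,11]. Let $K=0$, $z=re^{i\Omega t}$, $k=\kappa r$ and $X=(1-\Omega/\omega)/k$. The phase $\psi=\theta-\Omega t$ obeys $\dot\psi=k\omega(X-\sin\psi)$. Place the oscillators with $|X|\le1$ at $\psi=\arcsin X$, and give the others a density proportional to $1/|X-\sin\psi|$. This is a solution exactly when

$$r=\int_{|X|\le1}g\sqrt{1-X^2}\,d\omega,\qquad\int g\,Y(X)\,d\omega=0, \tag{S11}$$

where $Y=X$ for $|X|\le1$ and $Y=X-\mathrm{sgn}(X)\sqrt{X^2-1}$ otherwise.

*Lorentzian FD.* Let $\Delta\ne0$ and $\Omega=|w|^2/\Delta$. Then $X$ has a centred Lorentzian law of half-width $\ell=\gamma/(k|\Delta|)$. The second condition in (S11) holds by symmetry. The first reads $r=\sqrt{1+\ell^2}-\ell$, that is,

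$$r^2=1-\frac{2\gamma}{\kappa|\Delta|}.$$

This gives the waves of Cases 1 and 3 for every $\kappa>2\gamma/|\Delta|$.

*Optimality of $\sigma$.* Fix $\Omega>0$ and a small $k>0$. Let $g=g_0/\omega$ on the frequency interval $-L\le X\le1$, with $g_0$ fixed by normalization. Then $g\,d\omega=g_0k\,dX/(1-kX)$.

The integral $\int_{-L}^1Y\,dX/(1-kX)$ is positive for $L=1$. For $L=2$ it is negative when $k$ is small, since it tends to $\int_{-2}^{-1}Y\,dX<0$. So the second condition in (S11) holds for some $L\in(1,2)$. The first gives

$$r=g_0k\int_{-1}^1\frac{\sqrt{1-X^2}}{1-kX}\,dX=\frac{\pi g_0k}{1+\sqrt{1-k^2}}.$$

With $\kappa=k/r$, this undamped solution has $\Lambda_*=\pi\kappa g_0=1+\sqrt{1-k^2}=\sigma$. ∎
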